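\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\gh}{\mathfrak{h}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\rH}{\mathrm{H}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\bpar}[1]{\medskip\noindent$\bullet$\ \emph{#1}}

\title[Inverse scattering from the edge phase]{Inverse scattering from the edge phase for the magnetic Dirichlet Laplacian in a half-plane}
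\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Dirichlet Laplacian with constant magnetic field in a half-plane carries edge waves which all travel in the same direction. Between the first two Landau levels there is only one of them, so a local perturbation cannot reflect it and merely shifts its phase. We prove that this phase, known on an arbitrarily short energy interval, determines the perturbation up to translation along the edge and mirror symmetry. This holds for all bounded compactly supported electric potentials, and for local modifications of the domain, obstacles included. No smallness, smoothness, symmetry or genericity is assumed. The same is true of the total scattering phase between any two higher Landau levels. The proof continues the limiting values of the resolvent around the thresholds, whose monodromy permutes the edge channels.
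\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the operator $H$ obtained by imposing Dirichlet boundary conditions on
$$ L:=-\partial_x^2+(-i\partial_y-x)^2 $$
in the half-plane $\Omega:=\{(x,y)\in\R^2,\ x>0\}$. It describes an electron near the straight edge of a quantum Hall sample (see \cite{Ha,DBP,FGW}). The magnetic field equals $1$, and any other positive value reduces to this one by a dilation.

The spectrum of $H$ is $[1,+\infty)$. It is absolutely continuous, and its thresholds form the set $\cT$ of the Landau levels $E_n:=2n-1$, $n\in\N^*$. Put $G_0:=(-\infty,E_1)$ and $G_n:=(E_n,E_{n+1})$. At an energy in $G_n$ there are $n$ edge waves, all moving towards $y=-\infty$. Popoff and Soccorsi \cite{PS} proved a limiting absorption principle (LAP) for $H$ and pointed to scattering theory as an application.

The scatterers we have in mind are the \emph{local perturbations} of $H$. By this we mean the Dirichlet realization $P$ of $L+V$ in $L^2(\cO)$, where
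\begin{itemize}
\item $\cO\subset\R^2$ is a connected open set, equal to the interior of its closure, which coincides with $\Omega$ outside a disc;
\item $V\in L^\infty(\cO;\R)$ vanishes outside a disc.
\end{itemize}
Thus the sample may contain impurities and holes, and its edge may have dents and protrusions of any shape. At an energy $E\in G_n$, the effect of $P$ on the edge waves is given by a unitary $n\times n$ matrix $S(E)$. We call $\det S(E)$ the \emph{scattering phase}. For $E\in G_1$ the only edge wave is fully transmitted, whatever $P$ is, and is multiplied by this number of modulus one. Phases of this kind are what edge interferometers measure \cite{Ji}.

Much of the literature on edge states expresses how little they feel a perturbation. The absolutely continuous spectrum survives weak disorder \cite{DBP,FGW}, and more generally persists in bulk gaps \cite{BW} and in mobility gaps \cite{BY} of non-zero index. The phase does depend on the perturbation, and for potentials its singularities at the Landau levels were studied, through the spectral shift function, by Bruneau and Miranda \cite{BM}. Our purpose is to find out how much it knows about $P$.

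This is the scattering form of Kac's question on the shape of a drum. Without magnetic field the answer is negative in general, for drums \cite{GWW} as well as for the scattering phase of compactly supported metric perturbations in high dimension \cite{GP}. The positive results in dimension larger than one concern special classes, such as balls \cite{HZ} or symmetric analytic obstacles \cite{Ze}; see the survey \cite{DH}. General uniqueness theorems are available for waveguides and cylindrical ends \cite{ERY,IKL}, but their data consist of scattering amplitudes for infinitely many channels. For a Dirac model of a topological interface, a perturbation is recovered from the scattering matrix in \cite{BWW}, in a linearized or small data setting.

Here the data are a single function of one variable on a short interval, and the unknown is an arbitrary function or domain in the plane. Say that two local perturbations are \emph{congruent} if a map $(x,y)\mapsto(x,\pm y+a)$, $a\in\R$, carries one to the other. Congruent perturbations have equal scattering phases. Conversely, say that $P_1$ and $P_2$ are \emph{isophasal} if, for some $n\geq1$,
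\begin{equation}\label{iso}
\det S_1=\det S_2\ \text{ on a subset of $G_n$ having an accumulation point in $G_n$.}
\end{equation}
We shall prove that \emph{two isophasal potentials in $\Omega$ are congruent} (Theorem~\ref{T:pot}) and that \emph{two isophasal domains, with $V=0$, are congruent} (Theorem~\ref{T:dom}). So the transmission phase of the lowest edge wave on any subinterval of $(1,3)$ determines the profile of an impurity, or the number, the shapes and the positions of the holes of the sample. We know of no earlier uniqueness theorem from the scattering phase for $H$, nor of one for unrestricted local perturbations of another model in dimension larger than one.

The main step is Theorem~\ref{T:cyc}, which holds for all local perturbations. The wave numbers of the propagating and evanescent edge waves are the zeros of a parabolic cylinder function. Analytic continuation around the thresholds permutes them. Together with unitarity, this turns the scattering phase into the collection of all principal minors of an infinite scattering matrix. The zeros are so numerous that these minors can then be interpolated to arbitrary complex wave numbers.

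Several ingredients are borrowed. Continuation in the energy is used to reach evanescent modes in \cite{ERY,IKL}. That principal minors determine a suitably non-degenerate matrix, up to transposition and diagonal similarity, goes back to \cite{HL}. The last step for potentials is a variant of the reconstruction of a function from its triple correlation \cite{YI}, and the last step for domains is Schiffer's argument (see \cite{LP,CS}). We prove the versions that we need.

\subsection{Fiber decomposition and free waves}
The Fourier transform in $y$ decomposes $H$ into the Dirichlet operators $\gh(k):=-\partial_x^2+(x-k)^2$ in $L^2(\R_+)$, $k\in\R$. Let $\lambda_n(k)$, $n\in\N^*$, be their eigenvalues, which are simple, and let $u_n(\cdot,k)$ be real normalized eigenfunctions. By \cite[Lemma 2.1]{DBP}, $\lambda_n$ is an analytic bijection from $\R$ onto $(E_n,+\infty)$, and
\begin{equation}\label{vel}
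\lambda_n'(k)=-\left(\partial_xu_n(0,k)\right)^2<0 .
\end{equation}
Scalar products are linear in the first argument, and $\C^+$ is the open upper half-plane. We write $R(z):=(H-z)^{-1}$ and $R_P(z):=(P-z)^{-1}$. Notice that $P\geq1-\|V\|_\infty$.

For $(z,k)\in\C^2$, let $\phi(\cdot\,;z,k)$ be the solution of
$$ -\phi''+(x-k)^2\phi=z\phi,\qquad \phi(0)=0,\quad \phi'(0)=1, $$
and put
$$ \psi_{z,k}(x,y):=e^{iky}\phi(x;z,k). $$
This function solves $(L-z)\psi_{z,k}=0$ and vanishes on the edge. It is entire in $(z,k)$. By Gronwall's inequality, for fixed $z$, it is $O(e^{C|k|})$ on bounded subsets of $\Omega$, and so is its gradient. If $E=\lambda_n(k)$, then \eqref{vel} gives
\begin{equation}\label{flux}
\phi(\cdot\,;E,k)=\pm|\lambda_n'(k)|^{-1/2}u_n(\cdot,k),
\end{equation}
so $\psi_{E,k}$ is an edge wave of unit flux.

We also need the parabolic cylinder function $w_z(k):=U(-z/2,-\sqrt2\,k)$. It is entire in $(z,k)$, real for real arguments, and solves $w''=(k^2-z)w$. Its behavior at infinity is classical (see \cite[12.9.1 and 12.9.3]{DLMF}, and \cite{Si} for the uniformity in the parameter).

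\begin{lemma}\label{L:asy}
There are entire functions $c,c_\pm,c_\pm'$ of $z$, without zeros, such that the following hold as $|k|\to+\infty$, locally uniformly in $z\in\C$. If $|\arg(-k)|\leq\pi/2$, then
$$ w_z(k)=c(z)(-k)^{\frac{z-1}2}e^{-k^2/2}\left(1+O(k^{-2})\right). $$
If $0\leq\pm\arg k\leq\pi/2$, then
$$ w_z(k)=c_\pm(z)k^{\frac{z-1}2}e^{-k^2/2}\left(1+O(k^{-2})\right)+\frac{c_\pm'(z)}{\Gamma(\frac{1-z}2)}k^{-\frac{z+1}2}e^{k^2/2}\left(1+O(k^{-2})\right). $$
\end{lemma}

The last coefficient vanishes exactly for $z\in\cT$. The solution of the fiber equation which decays as $x\to+\infty$ is $x\mapsto w_z(k-x)$. Hence, for real $E$ and $k$, we have $w_E(k)=0$ if and only if $E=\lambda_n(k)$ for some $n$.

\section{Analytic continuation of the scattering phase}
Let $\cD:=\C^+\cup\bigcup_{n\geq0}G_n$. A function is said to be holomorphic (resp., meromorphic) on $\cD$ if it is so in a connected open neighborhood of $\cD$. Two such functions coincide on $\cD$ as soon as they agree on a set with an accumulation point in $\cD$. All the quantities below are defined in $\C^+$ and continued to $\cD$, which is how information passes from one interval $G_n$ to another.

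\subsection{Complex wave numbers}
For $n\geq0$ we introduce the involution $\sigma_n$ of $\Z$ given by
$$ \sigma_n(j):=j\ \text{ if }1\leq j\leq n,\qquad \sigma_n(j):=n+1-j\ \text{ otherwise}. $$

\begin{lemma}\label{L:zeros}
There are functions $\kappa_j$, $j\in\Z$, each holomorphic on $\cD$, with the following properties.
\begin{enumerate}
\item[(i)] For $z\in\C^+$, the $\kappa_j(z)$ are the zeros of $w_z$. The sequence $\Im\kappa_j(z)$ is strictly decreasing, and $\Im\kappa_1(z)<0<\Im\kappa_0(z)$.
\item[(ii)] For $n\geq0$ and $E\in G_n$, the numbers $\kappa_1(E),\dots,\kappa_n(E)$ are, in some order, $\lambda_1^{-1}(E),\dots,\lambda_n^{-1}(E)$. Moreover $\overline{\kappa_j(E)}=\kappa_{\sigma_n(j)}(E)$ for all $j\in\Z$.
\item[(iii)] For $z\in\C^+$, an entire function of exponential type which vanishes at $\kappa_j(z)$ for all large $j$ is identically zero.
\end{enumerate}
\end{lemma}

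\begin{proof}
The zeros of $w_z$ are simple, since $w_z$ is a non-trivial solution of a second order linear equation. Lemma~\ref{L:asy} has two consequences.

First, when $z$ stays in a compact subset of $\C\setminus\cT$, the zeros lying in a given strip $|\Im k|\leq T$ stay bounded. Second, for $z\notin\cT$ and large $k$ near the ray $\arg k=\pm\pi/4$, the equation $w_z(k)=0$ reads
$$ \exp(k^2-z\log k)=C_\pm\left(1+O(k^{-2})\right),\qquad C_\pm\neq0 . $$
Rouch\'e's theorem, applied in the variable $k^2-z\log k$, provides distinct zeros near this ray with
\begin{equation}\label{string}
k^2=\pm2i\pi p+O(\log p),
\end{equation}
one for each large integer $p$.

Next we order the zeros, by means of Hille's Green transform \cite{Hi}. Fix $\tau\in\R$ and put $f(s):=w_z(s+i\tau)$ and $h:=\Im(f'\bar f)$ for $s\in\R$. Then $h$ tends to $0$ at $-\infty$, vanishes at the zeros of $f$, and satisfies
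$$ h'(s)=(2\tau s-\Im z)|f(s)|^2 . $$
If $\tau\neq0$, then $h$ is strictly monotone on each side of $\Im z/(2\tau)$, so it vanishes at most once. If $\tau=0$ and $\Im z\neq0$, it does not vanish at all. Thus each horizontal line other than $\R$ contains at most one zero, and $\R$ contains none if $z\in\C^+$. For $z\in\C^+$ the imaginary parts of the zeros are therefore distinct, non-zero, locally finite and unbounded in both directions. So there is a unique labeling as in (i).

Let $z_0\in\cD$ and let $T>0$ be such that $w_{z_0}$ has no zero on $|\Im k|=T$. For $z$ in a small disc centered at $z_0$, the zeros in $|\Im k|<T$ are given by finitely many holomorphic functions of $z$. On the part of the disc lying in $\C^+$, which is connected, their imaginary parts neither vanish nor meet. Hence each of them coincides there with a fixed $\kappa_j$. Every $j$ occurs when $T$ is large enough, so $\kappa_j$ is holomorphic on $\cD$.

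For $E\in G_n$ the real zeros are $\lambda_1^{-1}(E),\dots,\lambda_n^{-1}(E)$. By \eqref{vel} they move into the lower half-plane when $E$ moves into $\C^+$, so they carry the labels $1,\dots,n$. The zeros with positive imaginary part, in increasing order of height, carry the labels $0,-1,\dots$. Their complex conjugates are the remaining zeros, and carry the labels $n+1,n+2,\dots$. This proves (ii).

Finally, by \eqref{string}, there is $c>0$ such that at least $cr^2$ of the points $\kappa_j(z)$, $j\geq1$, lie in $|k|\leq r$ for large $r$. By Jensen's formula, a non-zero entire function of exponential type has $O(r)$ zeros there. This proves (iii).
\end{proof}

\subsection{Limiting absorption principle and scattering matrix}
The material of this subsection is of a standard nature, and we include the proofs because we need it for non-real wave numbers.

Let $P$ be a local perturbation, and let $\cB$ be a closed disc centered at the origin outside which $\cO=\Omega$ and $V=0$. A \emph{cut-off} is a function $\chi\in C_0^\infty(\R^2;[0,1])$ equal to $1$ near $\cB$. Functions vanishing in $\cB$ are regarded as defined on both $\Omega$ and $\cO$. We denote by $\rH^1_{0,\rm loc}(\cO)$ the space of functions $v$ such that $\chi v\in\rH^1_0(\cO)$ for every cut-off. A \emph{Dirichlet solution} at energy $z$ is an element $\Psi$ of this space with $(L+V-z)\Psi=0$. In this case $\chi\Psi\in D(P)$, and
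\begin{equation}\label{green}
\langle(P-\bar z)v,\Psi\rangle=0\quad\text{for all }v\in D(P)\text{ with bounded support}.
\end{equation}
For $E\in G_n$ and $1\leq j\leq n$, we abbreviate $\psi_{E,\kappa_j(E)}$ to $\psi_j^E$.

\begin{lemma}\label{L:lap}
Let $\chi'$ be a cut-off. The map $z\mapsto R(z)\chi'$, with values in the operators from $L^2(\Omega)$ to $\rH^1_{0,\rm loc}(\Omega)$, extends holomorphically from $\C^+$ to $\cD$. Its values $R^+(E)$, $E\in G_n$, satisfy
\begin{equation}\label{jump}
\langle R^+(E)f,g\rangle-\langle f,R^+(E)g\rangle=i\sum_{j=1}^n\langle f,\psi^E_j\rangle\langle\psi^E_j,g\rangle
\end{equation}
for $f,g\in L^2(\Omega)$ with bounded supports. Similarly, $z\mapsto R_P(z)\chi'$ extends meromorphically to $\cD$, with values in the operators from $L^2(\cO)$ to $\rH^1_{0,\rm loc}(\cO)$.
\end{lemma}

\begin{proof}
As in \cite{PS}, we reduce to Cauchy integrals. Let $I$ be a compact subinterval of $G_n$. The fiber decomposition, \eqref{flux} and the change of variable $\lambda=\lambda_j(k)$ give
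\begin{equation}\label{cauchy}
R(z)f=R(z)1_{\R\setminus I}(H)f+\frac1{2\pi}\sum_{j=1}^n\int_I\frac{\langle f,\psi_j^\lambda\rangle\,\psi_j^\lambda}{\lambda-z}\,\rd\lambda .
\end{equation}
The first term is holomorphic across the interior of $I$. The numerator in the second one is analytic in $\lambda$, so we may push $I$ into the lower half-plane. This gives the extension, and \eqref{jump} is Plemelj's formula.

For $P$ we use the usual gluing construction (see \cite{SZ}). Take cut-offs $\chi_0,\dots,\chi_3$, each equal to $1$ near the support of the previous one, with $\chi_3\chi'=\chi'$. For $z_0\in\C^+$ put
$$ Q(z):=(1-\chi_0)R(z)(1-\chi_1)+\chi_2R_P(z_0)\chi_1 . $$
Then $(P-z)Q(z)=1+K(z)$, where
$$ K(z):=-[L,\chi_0]R(z)(1-\chi_1)+\left([L,\chi_2]+(z_0-z)\chi_2\right)R_P(z_0)\chi_1=\chi_3K(z). $$
The operator $K(z)\chi_3$ is holomorphic on $\cD$. It is compact for $z\in\C^+$, by Rellich's theorem and elliptic regularity up to the straight part of the boundary, and hence also for the continued values of $z$. If $z_0\in i\R_+$ is large, then $\|K(z_0)\|<1$. The analytic Fredholm theorem and the identity $R_P(z)\chi_3=Q(z)\chi_3(1+K(z)\chi_3)^{-1}$ yield the result.
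\end{proof}

Fix a cut-off $\chi$. For $z\in\C^+$ and $k,l\in\C$ we define the perturbed wave, its source and its \emph{amplitude} by
\begin{gather*}
\Psi_{z,l}:=(1-\chi)\psi_{z,l}+R_P(z)[L,\chi]\psi_{z,l},\qquad f_{z,l}:=[L,\chi]\Psi_{z,l},\\
t(z;k,l):=\langle f_{z,l},\psi_{\bar z,\bar k}\rangle=\int_\Omega f_{z,l}(x,y)\,e^{-iky}\phi(x;z,k)\,\rd x\,\rd y .
\end{gather*}
Thus $\Psi_{z,l}$ is the only Dirichlet solution at energy $z$ which differs from $(1-\chi)\psi_{z,l}$ by an element of $D(P)$. In particular it does not depend on $\chi$. Neither does $t$: changing $\chi$ to $\tilde\chi$ adds $(H-z)((\tilde\chi-\chi)\Psi_{z,l})$ to $f_{z,l}$, and \eqref{green} applies to $H$. Since $(1-\chi)\Psi_{z,l}-\psi_{z,l}$ lies in $D(H)$ and is mapped to $-f_{z,l}$ by $H-z$, we have
\begin{equation}\label{LS}
(1-\chi)\Psi_{z,l}=\psi_{z,l}-R(z)f_{z,l}\quad\text{in }\Omega .
\end{equation}

The function $t$ is holomorphic in $\C^+\times\C^2$, and of exponential type in $(k,l)$ for each $z$. By Lemma~\ref{L:lap}, $\Psi$, $f$ and $t$ extend meromorphically to $z\in\cD$. Their poles lie in a discrete subset $\cE$ of $\bigcup_nG_n$ which is independent of $(k,l)$. For real $E\in\cD\setminus\cE$, the function $\Psi_{E,l}$ is still a Dirichlet solution and \eqref{LS} holds with $R^+(E)$. For $E<1-\|V\|_\infty$ there is no pole, and the definitions above apply as they stand.

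\begin{proposition}\label{P:amp}
The amplitude has the following properties.
\begin{enumerate}
\item[(i)] If $E\in G_n\setminus\cE$ with $n\geq0$, then, omitting $E$ from the notation,
\begin{equation}\label{opt}
t(k,l)-\overline{t(\bar l,\bar k)}=-i\sum_{j=1}^n\overline{t(\kappa_j,\bar k)}\,t(\kappa_j,l),\qquad k,l\in\C .
\end{equation}
\item[(ii)] Translating $P$ by $(0,a)$ multiplies $t(z;k,l)$ by $e^{ia(l-k)}$. Reflecting $P$ in the $x$-axis changes $t(z;k,l)$ into $t(z;l,k)$.
\item[(iii)] If $E<1-\|V\|_\infty$, $l\in\C$ and $x$ is large enough, then the Fourier transform in $y$ of $\Psi_{E,l}-\psi_{E,l}$ is
$$ k\mapsto-(2\pi)^{-1/2}\,t(E;k,l)\,\frac{w_E(k-x)}{w_E(k)},\qquad k\in\R. $$
\end{enumerate}
\end{proposition}

\begin{proof}
We have $f_l=(P-E)(\chi\Psi_l)$, so $\langle f_l,\Psi_m\rangle=0$ for all $m\in\C$, by \eqref{green}. Therefore
$$ \langle f_l,(1-\chi)\Psi_m\rangle=-\langle(P-E)\chi\Psi_l,\chi\Psi_m\rangle=\langle(1-\chi)\Psi_l,f_m\rangle . $$
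Inserting \eqref{LS} on both sides, with $m=\bar k$, we get
$$ t(k,l)-\overline{t(\bar l,\bar k)}=\langle f_l,R^+f_{\bar k}\rangle-\langle R^+f_l,f_{\bar k}\rangle, $$
and (i) follows from \eqref{jump}.

The first claim of (ii) comes from $\psi_{z,l}(x,y)=e^{ial}\psi_{z,l}(x,y-a)$. For the second one, notice that the antiunitary map $v(x,y)\mapsto\overline{v(x,-y)}$ commutes with $L$ and, for real $E$, sends $\psi_{E,k}$ to $\psi_{E,\bar k}$. So for $E<1-\|V\|_\infty$ the amplitude of the reflected operator is $\overline{t(E;\bar k,\bar l)}$. This equals $t(E;l,k)$ by \eqref{opt} with $n=0$, and the identity extends analytically to $\cD$.

Finally, the kernel of $(\gh(k)-E)^{-1}$ is $w_E(k-x)\phi(x';E,k)/w_E(k)$ for $x>x'$. Thus (iii) follows from \eqref{LS}.
\end{proof}

For $n\geq1$ and $E\in G_n\setminus\cE$, the \emph{scattering matrix} is
\begin{equation}\label{Smat}
S(E):=\left(\delta_{jl}-i\,t(E;\kappa_j(E),\kappa_l(E))\right)_{1\leq j,l\leq n}.
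\end{equation}
It is unitary by \eqref{opt}. Hence its singularities are removable and it is analytic on $G_n$. By Proposition~\ref{P:amp}(ii), congruent perturbations have the same $\det S$.

The entries of $S$ are the transmission coefficients described in the introduction. Indeed, \eqref{cauchy}, \eqref{vel} and the Riemann--Lebesgue lemma show that $R^+(E)f$ tends to $0$ as $y\to+\infty$, and differs from $i\sum_j\langle f,\psi_j^E\rangle\psi_j^E$ by a term tending to $0$ as $y\to-\infty$, in the $L^2$ norm on strips of unit width. So, by \eqref{LS}, the solution $\Psi_{E,\kappa_l}$ comes in from $y=+\infty$ as $\psi_l^E$, and leaves towards $y=-\infty$ as $\sum_jS_{jl}(E)\psi_j^E$.

\subsection{Continuation around the thresholds}
We now extract from $\det S$ some information on the whole amplitude. This requires a family of determinants which is stable under the passage from one interval $G_n$ to another.

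\bpar{Suitable minors.}
Put $U_n:=\{j\in\Z,\ j\leq n\}$. For any set $U\subset\Z$ which differs from $U_0$ by finitely many elements, let $e_U:=1_U-1_{U_0}$ and
$$ m_U(z):=\det\left(\delta_{jl}-i\,e_U(j)\,t(z;\kappa_j(z),\kappa_l(z))\right)_{j,l\in\Lambda}. $$
Here $\Lambda$ is any finite set containing the support of $e_U$, and its choice is irrelevant. The function $m_U$ is holomorphic in $\C^+$ and meromorphic on $\cD$. We have $m_{U_0}=1$, and $m_{U_n}=\det S$ on $G_n$ for $n\geq1$. For $n\geq0$ we define an involution on these sets by
$$ \rho_nU:=\Z\setminus\sigma_n(U). $$
It satisfies $\rho_nU_0=U_n$. The next identity extends Jacobi's formula for the complementary minors of a unitary matrix.

\begin{lemma}\label{L:jac}
For every $n\geq0$ and every $U$ as above, we have
$$ m_{\rho_nU}=m_{U_n}\,\overline{m_U}\quad\text{and}\quad |m_{U_n}|=1\qquad\text{on }G_n\setminus\cE. $$
\end{lemma}

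\begin{proof}
Take $\Lambda=\{1-N,\dots,n+N\}$ with $N$ large. This set is invariant under $\sigma_n$. We regard functions on $\Lambda$ as diagonal matrices, and put
$$ \mathbf t_{jl}:=t(\kappa_j,\kappa_l),\qquad \mathbf s_{jl}:=\overline{t(\bar\kappa_l,\bar\kappa_j)} . $$
Since $\kappa_1,\dots,\kappa_n$ are real, \eqref{opt} reads
\begin{equation}\label{ts}
\mathbf t=\mathbf s\,(1-ie_{U_n}\mathbf t).
\end{equation}
By Lemma~\ref{L:zeros}(ii), $\mathbf s$ is obtained from the adjoint $\mathbf t^*$ by applying $\sigma_n$ to the rows and to the columns. Moreover $e_U\circ\sigma_n=e_{U_n}-e_{\rho_nU}$. Hence
$$ \overline{m_U}=\det(1+ie_U\mathbf t^*)=\det\left(1+i(e_{U_n}-e_{\rho_nU})\mathbf s\right). $$
In view of \eqref{ts}, we have
$$ \left(1+i(e_{U_n}-e_{\rho_nU})\mathbf s\right)(1-ie_{U_n}\mathbf t)=1-ie_{\rho_nU}\mathbf t, $$
and the first claim follows by taking determinants. The second one is the case $U=U_n$.
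\end{proof}

\bpar{Monodromy and interpolation.}
From now on $P_1$ and $P_2$ are two local perturbations, and the associated objects carry the index $1$ or $2$.

\begin{proposition}\label{P:minors}
If $P_1$ and $P_2$ are isophasal, then for all $z\in\C^+$, $N\in\N^*$ and $k_1,\dots,k_N\in\C$, we have
\begin{equation}\label{minors}
\det\left(\delta_{jl}-i\,t_1(z;k_j,k_l)\right)_{j,l\leq N}=\det\left(\delta_{jl}-i\,t_2(z;k_j,k_l)\right)_{j,l\leq N}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal U$ be the orbit of $U_0$ under the group generated by the $\rho_p$, $p\geq0$. By Lemma~\ref{L:jac}, neither $m_{1,U}$ nor $m_{2,U}$ vanishes identically when $U\in\mathcal U$. So $q_U:=m_{1,U}/m_{2,U}$ is meromorphic on $\cD$. Write $U\sim U'$ when $q_U=q_{U'}$. This is an equivalence relation on $\mathcal U$. Since $q_{\rho_pU}=q_{U_p}\overline{q_U}$ on $G_p$, the identity theorem gives
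\begin{equation}\label{inv}
U\sim U'\ \Longrightarrow\ \rho_pU\sim\rho_pU',\qquad p\geq0 .
\end{equation}

We have $\rho_{p+1}\rho_pU=\pi_p(U)$, where $\pi_p:=\sigma_{p+1}\circ\sigma_p$ is the monodromy around $E_{p+1}$. The permutation $\pi_p$ fixes $1,\dots,p$, sends $0$ to $p+1$, and sends every other integer $j$ to $j+1$. In particular $\pi_0$ is the unit shift, and for $p\geq1$ the product $\pi_{p-1}\circ\pi_p^{-1}$ is the transposition of $p$ and $p+1$. By \eqref{inv}, the relation $\sim$ is therefore invariant under the shift and under all finitely supported permutations of $\N^*$.

Assumption \eqref{iso} means that $U_0\sim U_n$ for some $n\geq1$. Shifting, we get $U_n\sim U_{2n}$, $U_{2n}\sim U_{3n}$, and so on. Hence $U_0\sim U_N$ for every positive multiple $N$ of $n$. Permutations of $\N^*$ leave $U_0$ invariant, so $U_0\sim U_0\cup J$ for every $J\subset\N^*$ with $N$ elements. As $q_{U_0}=1$, this says that \eqref{minors} holds whenever $k_1,\dots,k_N$ are distinct points of $\{\kappa_j(z),\ j\geq1\}$.

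For fixed $z$, both sides of \eqref{minors} are entire of exponential type in each variable. We apply Lemma~\ref{L:zeros}(iii) to $k_1$, then to $k_2$, and so on. At each step the requirement that the remaining points be distinct excludes only finitely many values. Thus \eqref{minors} holds on $\C^N$ for every positive multiple $N$ of $n$.

Finally, take $N=n$ and $k_1=\dots=k_n=k$. The two determinants are then $1-in\,t_1(z;k,k)$ and $1-in\,t_2(z;k,k)$, so $t_1(z;k,k)=t_2(z;k,k)$. For $k=\kappa_1(z)$ this gives $U_0\sim U_1$. We may therefore repeat the argument with $n=1$, and obtain \eqref{minors} for all $N$.
\end{proof}

The minors of order at most three are enough for our purpose.

\begin{theorem}\label{T:cyc}
Let $P_1$ and $P_2$ be isophasal local perturbations. Then, possibly after reflecting $P_2$ in the $x$-axis, we have
\begin{align}
t_1(k,l)\,t_1(l,k)&=t_2(k,l)\,t_2(l,k),\label{two}\\
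t_1(k,l)\,t_1(l,m)\,t_1(m,k)&=t_2(k,l)\,t_2(l,m)\,t_2(m,k),\label{three}
\end{align}
for all $k,l,m\in\C$ and at every energy $z\in\C^+$.
\end{theorem}

\begin{proof}
The cases $N=1,2$ of \eqref{minors} give $t_1(k,k)=t_2(k,k)$ and \eqref{two}. Let $A_1$ and $A_2$ be the two sides of \eqref{three}, and let $\tilde A_1$ and $\tilde A_2$ be the same products with the arguments of each factor interchanged. The case $N=3$ gives $A_1+\tilde A_1=A_2+\tilde A_2$, while \eqref{two} gives $A_1\tilde A_1=A_2\tilde A_2$. Hence
$$ (A_1-A_2)(A_1-\tilde A_2)=0 . $$
Both factors are holomorphic in the connected set $\C^+\times\C^3$, so one of them vanishes identically. By Proposition~\ref{P:amp}(ii), reflecting $P_2$ interchanges $A_2$ and $\tilde A_2$ and preserves \eqref{two}.
\end{proof}

\section{Determination of potentials and domains}
In this section we recover the perturbation from \eqref{two}--\eqref{three}. Although the phase was given on a short interval, these identities hold throughout $\C^+$, and we are free to choose the energy. We let it go to infinity in the case of potentials, and take it below the spectrum in the case of domains.

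\subsection{Electric potentials}

\begin{theorem}\label{T:pot}
Let $V_1,V_2\in L^\infty(\Omega;\R)$ have bounded supports. Then $H+V_1$ and $H+V_2$ are isophasal if and only if there are $a\in\R$ and a sign such that $V_1(x,y)=V_2(x,\pm y+a)$ almost everywhere.
\end{theorem}

\begin{proof}
Only the direct implication remains to be proved. We first compute a high energy limit of the amplitude of $P=H+V$. Here $\Psi_{z,l}=\psi_{z,l}-R_P(z)V\psi_{z,l}$ and $f_{z,l}=(H-z)(\chi\Psi_{z,l})+V\Psi_{z,l}$. So \eqref{green} gives
\begin{equation}\label{born}
t(z;k,l)=\langle V\psi_{z,l},\psi_{\bar z,\bar k}\rangle-\langle R_P(z)V\psi_{z,l},V\psi_{\bar z,\bar k}\rangle .
\end{equation}
Fix $\theta\in(-\pi/2,\pi/2)$ and $s\in\R$. For $\mu\to+\infty$, put
\begin{gather*}
z:=\mu^2+i\mu^{1/2},\qquad k_s:=\mu\sin\theta+s\cos\theta,\qquad \omega:=\mu\cos\theta,\\
\Theta_s(x):=(\omega-s\sin\theta)x+\tfrac12x^2\tan\theta .
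\end{gather*}
For bounded $x$ we have
$$ z-(x-k_s)^2=\Theta_s'(x)^2+O(\mu^{1/2})=\omega^2+O(\mu). $$
Hence $r:=\omega\phi(\cdot\,;z,k_s)-\sin\Theta_s$ satisfies $r(0)=0$, $r'(0)=O(1)$ and $r''+\omega^2r=O(\mu)\,r+O(\mu^{1/2})$. Duhamel's formula and Gronwall's inequality yield
$$ \omega\,\phi(x;z,k_s)=\sin\Theta_s(x)+O(\mu^{-1/2}) $$
uniformly for bounded $x$.

Since $\|R_P(z)\|\leq\mu^{-1/2}$, the last term of \eqref{born} is $o(\omega^{-2})$ for $k=k_s$ and $l=k_{s'}$. In the first term we write
$$ 2\sin\Theta_s\sin\Theta_{s'}=\cos\left((s'-s)x\sin\theta\right)-\cos(\Theta_s+\Theta_{s'}), $$
and discard the last cosine by the Riemann--Lebesgue lemma. We obtain
\begin{equation}\label{limit}
\lim_{\mu\to+\infty}4\omega^2\,t(z;k_s,k_{s'})=F\left((s'-s)(\sin\theta,\cos\theta)\right),
\end{equation}
where
$$ F(\zeta):=\int_{\R^2}V(|x|,y)\,e^{i(\zeta_1x+\zeta_2y)}\,\rd x\,\rd y . $$
The function $F$ is entire in $\C^2$ and even in $\zeta_1$, and $F(-\zeta)=\overline{F(\zeta)}$ on $\R^2$.

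Now let $V_1$ and $V_2$ be isophasal, and reflect $V_2$ if Theorem~\ref{T:cyc} requires it. We apply \eqref{two}--\eqref{three} with $(k,l,m)=(k_0,k_s,k_{2s})$ and pass to the limit by \eqref{limit}. This gives
\begin{align*}
F_1(\zeta)F_1(-\zeta)&=F_2(\zeta)F_2(-\zeta),\\
F_1(\zeta)^2F_1(-2\zeta)&=F_2(\zeta)^2F_2(-2\zeta),
\end{align*}
for $\zeta$ in a dense subset of $\R^2$, hence for all $\zeta\in\C^2$. If one of the potentials is zero, the first identity shows that the other is zero as well. Otherwise $g:=F_1/F_2$ is a non-zero meromorphic function in $\C^2$, with $|g|=1$ almost everywhere on $\R^2$, and
$$ g(2\zeta)=g(\zeta)^2 . $$
The order of $g$ along an irreducible analytic hypersurface $Y$ is thus $2^p$ times its order along $2^{-p}Y$, for every $p\in\N$. So this order is zero, and $g$ is entire without zeros.

In particular $g(0)=1$, and $g=e^h$ with $h$ entire, $h(0)=0$ and $h(2\zeta)=2h(\zeta)$. Therefore $h$ is linear. It is purely imaginary on $\R^2$ and even in $\zeta_1$, so $g(\zeta)=e^{-ia\zeta_2}$ with $a\in\R$. This means that $V_1(x,y)=V_2(x,y+a)$.
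\end{proof}

\begin{remark}
For potentials, \eqref{Smat} and \eqref{born} form the usual stationary representation of the scattering matrix of the pair $(H+V,H)$. The Birman--Krein formula then gives $\det S=e^{-2i\pi\xi}$ almost everywhere, where $\xi$ is the spectral shift function (see \cite{Ya,BM}). So $\xi$, known modulo $1$ on any subset of $(1,+\infty)$ of positive measure, determines $V$ up to congruence.
\end{remark}

\subsection{Shape of the sample}
We turn to the local perturbations with $V=0$. Their boundaries may be arbitrarily rough, and may have infinitely many components.

\begin{theorem}\label{T:dom}
Let $\cO_1$ and $\cO_2$ be connected open subsets of $\R^2$, each equal to the interior of its closure, which coincide with $\Omega$ outside a disc. Then the Dirichlet realizations of $L$ in $\cO_1$ and $\cO_2$ are isophasal if and only if $\cO_1$ is the image of $\cO_2$ under a map $(x,y)\mapsto(x,\pm y+a)$, $a\in\R$.
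\end{theorem}

The proof has two parts, and takes place at the energy $z=0$, which lies below both spectra. We first show that a single wave determines the domain. We then use this twice: to remove the ambiguity left by \eqref{two}--\eqref{three}, and to conclude.

\subsubsection{Determination by a single wave}

\begin{lemma}\label{L:schiffer}
Let $\cO_1$ and $\cO_2$ be as in Theorem~\ref{T:dom}. If $t_1(0;\cdot,l)=t_2(0;\cdot,l)$ for some $l\in\C$, then $\cO_1=\cO_2$.
\end{lemma}

\begin{proof}
Let $\Psi_1$ and $\Psi_2$ be the two perturbed waves associated with $(z,l)=(0,l)$. They are real analytic in their domains, because $L$ is elliptic with analytic coefficients. They are not zero, because $(1-\chi)\psi_{0,l}\notin L^2$. By Proposition~\ref{P:amp}(iii) they agree for large $x$. Choose the same disc $\cB$ for both domains, and let $\cC$ be the connected component of $\cO_1\cap\cO_2$ containing $\Omega\setminus\cB$. Then $\Psi_1=\Psi_2$ in $\cC$.

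The functions $v_j:=\chi|\Psi_j|$, extended by zero, lie in $\rH_0^1(\cO_j)$. So $\min(v_1,v_2)$ lies in $\rH^1_0(\cO_1\cap\cO_2)$. Its restriction to the component $\cC$, which is $v_11_{\cC}$, therefore lies in $\rH_0^1(\cC)$. Since $\cO_1\setminus\cC\subset\cB$, we deduce that
$$ h:=|\Psi_1|\,1_{\cO_1\setminus\cC}=v_1-v_11_{\cC} $$
is a non-negative element of $\rH_0^1(\cO_1)$ with bounded support.

As $L\Psi_1=0$, Kato's inequality shows that $|\Psi_1|$ is subharmonic in $\cO_1$. Moreover, at almost every point, either $\nabla h=0$ or $\nabla h=\nabla|\Psi_1|$. Hence
$$ \int_{\cO_1}|\nabla h|^2=\int_{\cO_1}\nabla|\Psi_1|\cdot\nabla h\leq0, $$
and $h=0$. The zero set of the analytic function $\Psi_1$ in the connected set $\cO_1$ is negligible, so $\cO_1\setminus\cC$ is negligible. Thus the open set $\cO_1\setminus\overline{\cO_2}$ is empty, and $\cO_1$ is contained in the interior of $\overline{\cO_2}$, which is $\cO_2$. The reverse inclusion follows by symmetry.
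\end{proof}

\subsubsection{Completion of the proof of Theorem~\ref{T:dom}}
Assume that the two operators are isophasal, and reflect $\cO_2$ if Theorem~\ref{T:cyc} requires it. By continuity, \eqref{two}--\eqref{three} hold at $z=0$, and we omit this argument from now on. By \eqref{opt} with $n=0$, we have
\begin{equation}\label{herm}
t_j(k,l)=\overline{t_j(\bar l,\bar k)},\qquad j=1,2 .
\end{equation}

The amplitude of $\Omega$ itself is zero. If one of the domains is $\Omega$, then \eqref{two} shows that the other amplitude vanishes too, and both domains equal $\Omega$ by Lemma~\ref{L:schiffer}. So we may assume that neither of them is $\Omega$. Comparing each of them with $\Omega$ in Lemma~\ref{L:schiffer}, and using \eqref{herm}, we find that
\begin{equation}\label{nonzero}
t_j(\cdot,k)\not\equiv0\quad\text{and}\quad t_j(k,\cdot)\not\equiv0,\qquad k\in\C,\ j=1,2 .
\end{equation}

Thus $d(k):=t_1(k,0)/t_2(k,0)$ is a non-zero meromorphic function. By \eqref{two} we have $t_1(0,k)/t_2(0,k)=1/d(k)$, so \eqref{three} with $m=0$ becomes
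\begin{equation}\label{gauge}
t_1(k,l)=\frac{d(k)}{d(l)}\,t_2(k,l).
\end{equation}
A zero $k$ of $d$ would give $t_1(k,\cdot)\equiv0$, and a pole would give $t_2(k,\cdot)\equiv0$. Both are excluded by \eqref{nonzero}. Hence $t_1(\cdot,0)$ and $t_2(\cdot,0)$ have the same zeros, with the same multiplicities. They are of exponential type, so Hadamard's factorization theorem yields $d(k)=e^{\alpha k+\beta}$ with $\alpha,\beta\in\C$. Inserting \eqref{gauge} into \eqref{herm}, we get $\bar\alpha=-\alpha$. Therefore
$$ t_1(k,l)=e^{ia(l-k)}\,t_2(k,l)\quad\text{for some }a\in\R . $$
By Proposition~\ref{P:amp}(ii), the right-hand side is the amplitude of $\cO_2+(0,a)$. Lemma~\ref{L:schiffer} then gives $\cO_1=\cO_2+(0,a)$. The converse implication was noticed after \eqref{Smat}, so the proof is complete. \qed

\begin{remark}
Theorem~\ref{T:cyc} allows the domain and the potential to vary together, but we have not proved that the phase determines both of them simultaneously. The missing step is to exclude zeros and poles of the factor $d$ in \eqref{gauge}, which correspond to waves $\psi_{z,k}$ that are not scattered. Nor do we claim any stability estimate, since the proofs rest on analytic continuation.
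\end{remark}

\begin{remark}
The magnetic field enters the proof of Proposition~\ref{P:minors} in two ways. First, the edge channels open one at a time and the thresholds are not attained, so that turning around a Landau level shifts infinitely many complex wave numbers at once. Second, the number of these wave numbers in a disc grows like the square of the radius, while the amplitude is only of exponential type. In a straight planar waveguide without magnetic field, a threshold merely exchanges two wave numbers and their counting function grows linearly, so neither step is available.
\end{remark}

\end{document}
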